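\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{theoremintro}
\newtheorem{thmintro}[theoremintro]{Theorem}
\renewcommand*{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\omax}{\otimes_{\max}}

\title[Converses to the Choi--Effros theorem]{Converses to the Choi--Effros theorem in $KK$-theory and for group actions}
\author{Claude}
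\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A completely positive map from a separable $C^*$-algebra into a quotient always has an asymptotic lift, but need not have a completely positive one. We determine in two settings when asymptotic lifts can be dispensed with. First, for a separable exact $C^*$-algebra $A$, we show that $KK(A,-)$ is half-exact, or equivalently agrees with $E(A,-)$, if and only if $A$ is $KK$-equivalent to a nuclear $C^*$-algebra. This is the converse to a theorem of Skandalis, and it fails without exactness. Second, we show that an action of a countable group on a separable nuclear $C^*$-algebra is amenable if and only if its tensor product with the Bernoulli shift satisfies the equivariant Choi--Effros theorem, in stabilized form. In particular, that theorem holds for all actions of a group $G$ on separable nuclear $C^*$-algebras exactly when $G$ is amenable.
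\end{abstract}

\maketitle

\section{Introduction}

Much of the extension theory of $C^*$-algebras depends on completely positive lifts. Choi and Effros \cite{CE} proved that a completely positive contraction from a separable nuclear $C^*$-algebra into a quotient always has such a lift, and Anderson \cite{An} showed that this fails for general separable algebras. One remedy is to impose the algebraic conditions only asymptotically. The $E$-theory of Connes and Higson \cite{CH} is built on this idea. More recently, Forough, Gardella and Thomsen \cite{FGT} proved that every completely positive contraction on a separable $C^*$-algebra has a path of lifts which is asymptotically linear and asymptotically completely positive, and which is asymptotically equivariant if the given map is equivariant.

In this paper we ask when these asymptotic substitutes are really needed. We answer the question at the level of bivariant $K$-theory for exact $C^*$-algebras, and at the level of equivariant maps for nuclear ones.

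Kasparov's functor $KK(A,-)$ is half-exact on extensions that have a completely positive section, while $E(A,-)$ is half-exact on all extensions. The two agree exactly when $KK(A,-)$ is half-exact \cite{Hi,CH}. Skandalis \cite{S1} proved that this is the case when $A$ is \emph{$K$-nuclear}, meaning that the unit of $KK(A,A)$ is represented by a nuclear Kasparov bimodule. He also showed that $KK$ is not half-exact in general \cite{S2}. Our first theorem says that for exact algebras his sufficient condition is necessary. Here LLP stands for Kirchberg's local lifting property \cite{Ki}.

\begin{thmintro}\label{A}
Let $A$ be a separable exact $C^*$-algebra. The following are equivalent:
\begin{enumerate}
\item $KK(A,-)$ is half-exact on separable $C^*$-algebras.
\item The canonical map $KK(A,B)\to E(A,B)$ is bijective for all separable $B$.
\item $A$ is a retract in $KK$ of a separable $C^*$-algebra with the LLP.
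\item $A$ is $K$-nuclear.
\item $A$ is $KK$-equivalent to a separable nuclear $C^*$-algebra.
\end{enumerate}
\end{thmintro}

The implications (5)$\Rightarrow$(4)$\Rightarrow$(1)$\Leftrightarrow$(2) are classical and hold for all separable $A$. The main point is (3)$\Rightarrow$(5). The theorem applies, for example, to the reduced $C^*$-algebra of any countable exact group. Exactness cannot be omitted; see Remark~\ref{exactneeded}.

Now let $G$ be a countable discrete group. A \emph{$G$-algebra} is a $C^*$-algebra with an action of $G$, written $a\mapsto g\cdot a$. Equivariant lifts fail for elementary reasons: for the translation action of $\Z$, the restriction map $C(\Z\cup\{\pm\infty\})\to C(\{\pm\infty\})$ has no equivariant section, because invariant functions are constant. Such examples disappear after tensoring with the compact operators $\K_G$ on $\ell^2(G)$, equipped with the action $\operatorname{Ad}\lambda$. We therefore call an equivariant completely positive contraction $\varphi\colon A\to E/I$, with $I$ an invariant ideal in a $G$-algebra $E$, \emph{stably liftable} if $\varphi\otimes\id_{\K_G}$ lifts to an equivariant completely positive contraction $A\otimes\K_G\to E\otimes\K_G$.

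Let $X=\{\pm1\}^G$ be the Bernoulli shift. In Section~\ref{sec:eq} we describe a locally finite group $W$, on which $G$ acts, and an equivariant surjection $C^*(W)\to C(X)$ of AF algebras. Crossed products are full unless otherwise indicated.

\begin{thmintro}\label{B}
Let $G$ be a countable group and let $A$ be a separable nuclear $G$-algebra. The following are equivalent:
\begin{enumerate}
\item The action of $G$ on $A$ is amenable.
\item For every separable nuclear $G$-algebra $D$, every equivariant completely positive contraction from $A\otimes D$ to a quotient $G$-algebra is stably liftable.
\item The identity of $A\otimes C(X)$ is stably liftable to $A\otimes C^*(W)$.
\item $(A\otimes C(X))\rtimes G$ has the lifting property.
\end{enumerate}
\end{thmintro}

Taking $A=\C$, we see that the equivariant Choi--Effros theorem holds for $G$ if and only if $G$ is amenable. For every nonamenable $G$ it fails for an extension of AF algebras with commutative quotient, so the equivariance of the lifts in \cite{FGT} cannot be made exact, even stably. We also find that the full $C^*$-algebra of the lamplighter group $(\Z/2)\wr G$ has the lifting property if and only if $G$ is amenable. Unlike \cite{FGT}, we treat only discrete groups.

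That (1) implies the other conditions in Theorem~\ref{B} is essentially known, by \cite{AD} and an averaging argument of the kind used by Baaj and Skandalis \cite{BS}. In the other direction, the closest earlier result is that of Ioana, Spaas and Wiersma \cite{ISW}. They used relative property (T) to show that $C(\mathbb T^2)\rtimes SL_2(\Z)$ fails the LLP, by deforming the torus. Very recently Ioana \cite{I} and Roydor \cite{R} proved that $C^*(\F_2\times\F_2)$ fails the LLP; see \cite{FW} for a survey of the earlier examples. Our argument also deforms the coefficient algebra, but it uses nothing about the action beyond nonamenability.

The proofs are independent of each other. Their main steps are as follows.

\begin{enumerate}
\item[\textbf{Step 1:}] If $KK(A,-)$ is half-exact, then $A$ is a retract of an algebra with the LLP. The identity of $SA\otimes\K$ is then approximately homotopic to completely positive maps that factor through such an algebra.
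\item[\textbf{Step 2:}] We compose infinitely many of these maps. The generalized inductive limit $N$ is nuclear, because it passes a test involving free group factors (Proposition~\ref{test}).
\item[\textbf{Step 3:}] The homotopies from Step 1 exhibit $A$ as a retract of $N$ (Theorem~\ref{telescope}). This gives Theorem~\ref{A}.
\item[\textbf{Step 4:}] For Theorem~\ref{B}, we approximate $C(X)$ by algebras in which distant coordinates commute or anticommute at random. A nonamenable random walk meets linearly many distant coordinates. This produces a spectral gap that is independent of the quality of the approximation (Proposition~\ref{gap}), and such a gap rules out a section.
\end{enumerate}

We write $\odot$ and $\otimes$ for the algebraic and minimal tensor products, and \emph{cpc} for ``completely positive and contractive''. The suspension of $A$ is $SA$, and $\K$ denotes the compact operators on a separable Hilbert space.

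\section{Nuclear limits of liftable maps}

\subsection{A test for nuclearity}

Let $\F_k$ be the free group on $s_1,\dots,s_k$, with group von Neumann algebra $L(\F_k)$. By \cite[Proposition 1.1]{HP}, contractions $x_1,\dots,x_k$ in any $C^*$-algebra satisfy
\begin{equation}\label{HP}
\Big\|\sum_{i=1}^k x_i\otimes\lambda(s_i)\Big\|_{\min}\le 2\sqrt k .
\end{equation}
We need to know that, in a nonnuclear algebra, this inequality fails for the maximal norm. The starting point is the Connes--Haagerup criterion \cite[Lemma 2.2]{H2}: a finite von Neumann algebra is injective if and only if $\|\sum_{i=1}^n zw_i\otimes\overline{zw_i}\|=n$ for all unitaries $w_1,\dots,w_n$ and all nonzero central projections $z$.

\begin{lemma}\label{unitaries}
Let $N$ be a $C^*$-algebra which is not nuclear. Then there are $k\ge9$, a representation of $N$ on a Hilbert space $H$, a unit vector $\xi\in H$, contractions $x_1,\dots,x_k\in N$, and unitaries $v_1,\dots,v_k$ in the commutant of $N$, such that
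\[
\Big\|\sum_i v_i\otimes\overline{v_i}\Big\|\le\frac k{20}
\quad\text{and}\quad
\re\sum_i\langle x_iv_i\xi,\xi\rangle>\frac{2k}3 .
\]
\end{lemma}

\begin{proof}
The bidual $N^{**}$ is not injective \cite[Chapter 9]{BO}. It therefore has a noninjective summand $M$ which is either finite or properly infinite. In the first case put $\widetilde M=M$. In the second, Takesaki duality \cite{T} gives
\[
M\cong M\,\overline\otimes\,B(L^2(\R))\cong\widetilde M\rtimes_\theta\R
\]
with $\widetilde M$ semifinite. Since $\R$ is amenable, $\widetilde M$ is not injective.

In both cases, fix a faithful normal semifinite trace $\Tr$ on $\widetilde M$. The projections of finite trace increase to $1$, so one of the corresponding corners is not injective. The criterion above gives a nonzero projection $p$ of finite trace and unitaries $w_1,\dots,w_n\in p\widetilde Mp$ with $\|\sum w_i\otimes\overline{w_i}\|<n$. Replacing this list by the list of all products of a fixed large length, we obtain $k\ge9$ unitaries with $\|\sum w_i\otimes\overline{w_i}\|\le k/20$.

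Let $H_0=L^2(\widetilde M,\Tr)p$ and $\xi_0=\Tr(p)^{-1/2}p$, and let $v_i$ be right multiplication by $w_i^*$ on $H_0$. These unitaries commute with $\widetilde M$ and satisfy the first inequality, and $w_iv_i\xi_0=\xi_0$. If $M$ is finite, take $H=H_0$ and $\xi=\xi_0$. Otherwise let $M$ act on $H=L^2(\R,H_0)$ by the regular representation, so that $(x\zeta)(t)=\theta_{-t}(x)\zeta(t)$ for $x\in\widetilde M$, and let $v_i$ act pointwise. Take $\xi=\chi\otimes\xi_0$, where $\chi\in L^2(\R)$ is a unit vector supported close to $0$. Then each $\langle w_iv_i\xi,\xi\rangle$ is as close to $1$ as we wish. Finally, use Kaplansky's density theorem to replace the $w_i$ by contractions in $N$.
\end{proof}

\begin{prop}\label{test}
Let $N$ be a $C^*$-algebra which is not nuclear. Then there are $k$ and contractions $x_1,\dots,x_k\in N$ such that $\sum_i x_i\otimes\lambda(s_i)$ has norm greater than $2\sqrt k$ in $N\omax L(\F_k)$.
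\end{prop}

\begin{proof}
Take the data from Lemma~\ref{unitaries}. Let $w\mapsto v_w$ be the representation of $\F_k$ with $v_{s_i}=v_i$, and put $r=3/\sqrt k\le1$. The operator
\[
V=\sum_i(v_i\otimes\overline{v_i}+v_i^*\otimes\overline{v_i^*})
\]
has norm at most $k/10$. Bounding a sum over reduced words by the sum over all words, we get, for $\eta\in H$,
\[
\sum_{|w|=l}|\langle v_w\xi,\eta\rangle|^2\le\langle V^l(\xi\otimes\overline\xi),\eta\otimes\overline\eta\rangle\le(k/10)^l\|\eta\|^2 .
\]
Hence $\sum_wr^{2|w|}|\langle av_w\xi,\xi\rangle|^2\le10\|a\|^2$ for $a$ in the unitization $N^\dagger$. Writing $\widehat y(w)$ for the Fourier coefficients of $y\in L(\F_k)$, we can therefore define a functional on $N^\dagger\odot L(\F_k)$ by
\[
\omega(a\otimes y)=\sum_{w\in\F_k}r^{|w|}\langle av_w\xi,\xi\rangle\,\widehat y(w).
\]
It is unital, and $|\omega(a\otimes y)|\le\sqrt{10}\,\|a\|\,\|y\|_2$.

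For a finite sum $x=\sum_ga_g\otimes\lambda(g)$ we have
\[
\omega(x^*x)=\sum_{g,h}r^{|g^{-1}h|}\langle a_hv_h\xi,a_gv_g\xi\rangle\ge0,
\]
because $w\mapsto r^{|w|}$ is positive definite \cite{H1}. By Kaplansky's theorem and the $2$-norm estimate, $\omega$ is positive on all of $N^\dagger\odot L(\F_k)$. It is thus a state for the maximal norm, and
\[
\re\omega\Big(\sum_ix_i\otimes\lambda(s_i)\Big)=r\re\sum_i\langle x_iv_i\xi,\xi\rangle>2\sqrt k.\qedhere
\]
\end{proof}

We use the following results of Kirchberg; see \cite{Ki} and \cite[Chapter 13]{BO}. A $C^*$-algebra $J$ has the LLP if and only if $J\omax M=J\otimes M$ for all injective von Neumann algebras $M$. The algebra $C^*(\F_\infty)$ has the lifting property, and hence the LLP. For separable algebras, both properties pass to ideals and to tensor products with nuclear algebras.

\begin{defn}
A map $\psi\colon B\to N$ \emph{factors through the LLP} if it is a composition of cpc maps $B\to J\to N$, where $J$ has the LLP.
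\end{defn}

The next lemma is a standard application of Kirchberg's methods.

\begin{lemma}\label{factor}
Let $B$ be exact, and suppose that $\psi\colon B\to N$ factors through the LLP. Then $\psi\otimes\id\colon B\otimes L(\F_k)\to N\omax L(\F_k)$ is contractive.
\end{lemma}

\begin{proof}
Let $\psi$ factor through $J$. Since $\F_k$ is residually finite, $L(\F_k)$ embeds, with a conditional expectation, in a tracial ultraproduct $M/I$, where $M$ is a product of matrix algebras. The cpc map
\[
B\otimes M\to J\otimes M=J\omax M\to N\omax(M/I)\to N\omax L(\F_k)
\]
vanishes on $B\otimes I$. By exactness it descends to a contraction on $B\otimes(M/I)$. Its restriction to $B\otimes L(\F_k)$ is $\psi\otimes\id$.
\end{proof}

\subsection{A telescope of asymptotic morphisms}

A \emph{cpc asymptotic morphism} $B\to B'$ is a pointwise continuous family $(\alpha_t)_{t\ge1}$ of cpc maps such that $\alpha_t(bc)-\alpha_t(b)\alpha_t(c)\to0$ for all $b,c\in B$. The convergence is automatically uniform on compact sets. A homotopy is a cpc asymptotic morphism $H\colon B\to C([0,1],B')$, and we write $H_t^s$ for $H_t$ evaluated at $s$. Families whose difference tends to zero pointwise are homotopic, by linear interpolation. For separable algebras, the composition of $\alpha$ and $\beta$ is the homotopy class of $(\beta_{r(t)}\alpha_t)_t$, for any sufficiently fast reparametrization $r$.

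The construction below combines the generalized inductive limits of Blackadar and Kirchberg \cite{BK} with the type of telescope used in shape theory \cite{D}.

\begin{thm}\label{telescope}
Let $B$ be separable and exact. Suppose that $H\colon B\to C([0,1],B)$ is a cpc asymptotic morphism such that, for every $t$, we have $H_t^0=\id_B$ and $H_t^1$ factors through the LLP. Then there are a separable nuclear $C^*$-algebra $N$ and cpc asymptotic morphisms $\alpha\colon B\to N$ and $\beta\colon N\to B$ whose composition is homotopic to $\id_B$.
\end{thm}

\begin{proof}
Let $(b_i)$ be a dense sequence in $B$. We choose compact sets $K_n\subseteq B$ and parameters $t_n$ recursively, with the notation
\[
h_n^s=H_{t_n}^s,\qquad \psi_n=h_n^1,\qquad \psi_{m,n}=\psi_{m-1}\cdots\psi_n,\qquad\psi_{n,n}=\id .
\]
Start with $K_1=\{b_1\}$. Given $K_n$, choose $t_n$ so that
\begin{equation}\label{mult}
\|h_n^s(bc)-h_n^s(b)h_n^s(c)\|\le2^{-n}\qquad(b,c\in K_n,\ s\in[0,1]),
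\end{equation}
and put
\[
K_{n+1}=\{h_n^s(b):b\in K_n,\ s\in[0,1]\}\cup\{\psi_{n+1,j}(b_i):i,j\le n+1\}.
\]
These sets increase and have dense union. By \eqref{mult} and telescoping, any composition $\Phi=h_m^{s_m}\cdots h_n^{s_n}$ satisfies
\begin{equation}\label{comp}
\|\Phi(bc)-\Phi(b)\Phi(c)\|\le2^{1-n}\qquad(b,c\in K_n).
\end{equation}

\emph{The algebra $N$.} Define cpc maps $\iota_n\colon B\to\prod B/\bigoplus B$ by $\iota_n(b)=(\psi_{m,n}(b))_{m\ge n}$. Then $\iota_n=\iota_{n+1}\psi_n$. Let $N$ be the closure of $\bigcup_n\iota_n(B)$. The sets $\iota_n(K_n)$ increase, and their union is dense in $N$ because it contains every $\iota_j(b_i)$. By \eqref{comp}, a product of two elements of $\iota_n(K_n)$ is within $2^{1-n}$ of $\iota_n(B)$. So $N$ is a separable $C^*$-algebra.

Suppose that $N$ is not nuclear, and take $x_1,\dots,x_k$ as in Proposition~\ref{test}. Since $\|\iota_n(b)\|=\lim_m\|\psi_{m,n}(b)\|$, after a small perturbation we may assume that $x_i=\iota_n(c_i)$ for a single $n$ and contractions $c_i\in B$. The map $\iota_n=\iota_{n+1}\psi_n$ factors through the LLP. Lemma~\ref{factor} and \eqref{HP} then give $\|\sum x_i\otimes\lambda(s_i)\|_{\max}\le2\sqrt k$, a contradiction. Thus $N$ is nuclear.

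\emph{The maps $\alpha$ and $\beta$.} For $t\in[n,n+1]$ put
\[
\alpha_t=\iota_{n+1}h_n^{n+1-t}.
\]
This is a continuous path from $\iota_n$ to $\iota_{n+1}$, and $\alpha$ is asymptotically multiplicative by \eqref{comp}.

By the Choi--Effros theorem, the inclusion $N\subseteq\prod B/\bigoplus B$ has a cpc lift $(\sigma_m)_m\colon N\to\prod B$. The maps $\sigma_m$ are asymptotically multiplicative, and
\begin{equation}\label{sigma}
\lim_{m\to\infty}\|\sigma_m(\iota_n(b))-\psi_{m,n}(b)\|=0
\end{equation}
for each $n$, uniformly for $b$ in compact sets. By density, $\sigma_{m+1}(x)-\psi_m\sigma_m(x)\to0$ for all $x\in N$. Put
\[
\beta_t=h_m^{2(t-m)}\sigma_m\qquad\text{for }t\in[m,m+\tfrac12],
\]
and on $[m+\frac12,m+1]$ interpolate linearly between $\psi_m\sigma_m$ and $\sigma_{m+1}$. For $x\in\iota_n(K_n)$, the distance from $\sigma_m(x)$ to $K_m$ tends to zero by \eqref{sigma}. Together with \eqref{mult}, this shows that $\beta$ is a cpc asymptotic morphism.

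\emph{The composition.} Let $r$ be a reparametrization with $r(t)\ge t+2$. For $j\ge1$ and $\mu\in[0,1]$, put
\[
e_j(t)=\min\{1,\ (j+1-t)_+,\ 2(r(t)-j)_+\},\qquad
\Phi_t^\mu=\cdots h_2^{\mu e_2(t)}h_1^{\mu e_1(t)} .
\]
Locally in $t$, all but finitely many factors are the identity, and the factors with $j\le t-1$ always are. So $\Phi$ is a homotopy by \eqref{comp}, and $\Phi_t^0=\id_B$. If $t\in[n,n+1]$ and $r(t)\in[m,m+1]$, then
\[
\Phi_t^1=h_m^{\min\{1,\,2(r(t)-m)\}}\,\psi_{m,n+1}\,h_n^{n+1-t}.
\]
By \eqref{sigma}, whenever $r$ grows fast enough we have
\[
\|\beta_{r(t)}\alpha_t(b_i)-\Phi_t^1(b_i)\|\le1/n\qquad(t\in[n,n+1],\ i\le n).
\]
Hence the composition of $\alpha$ and $\beta$ is homotopic to $\id_B$.
\end{proof}

\section{Excision and $K$-nuclearity}

We use the theorem of Houghton-Larsen and Thomsen \cite{HT}: for separable $A$ and $A'$, the group $KK(A,A')$ is the group of homotopy classes of cpc asymptotic morphisms $SA\otimes\K\to SA'\otimes\K$, and the Kasparov product corresponds to composition.

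Every separable $A$ fits into an extension
\begin{equation}\label{free}
0\longrightarrow J\longrightarrow P\overset{q}{\longrightarrow}A\longrightarrow0
\end{equation}
in which $P$ is separable and contractible, and $J$ has the lifting property. Indeed, let $P_0$ be the preimage of $A$ under a surjection from $C^*(\F_\infty)$ onto the unitization of $A$. Put $P=C_0((0,1],P_0)$, and let $q$ be induced by evaluation at $1$. Then $J$ is an ideal in $C_0((0,1])\otimes C^*(\F_\infty)$.

\begin{proof}[Proof of Theorem~\ref{A}]
The implications (5)$\Rightarrow$(4)$\Rightarrow$(1) are in \cite{S1}, and (1)$\Leftrightarrow$(2) follows from the universal property of $E$-theory; see \cite{Hi,CH} and \cite[Section 25]{Bl}.

(1)$\Rightarrow$(3). Let $C_q$ be the mapping cone of $q$ in \eqref{free}, with the inclusions $e\colon J\to C_q$ and $j\colon SA\to C_q$. The extension $0\to SA\to C_q\to P\to0$ is semisplit and $P$ is contractible, so $j$ is a $KK$-equivalence. The functor $KK(SA,-)\cong KK(A,S(-))$ is half-exact and homotopy invariant, so it takes $e$ to an isomorphism \cite[Section 21.4]{Bl}. Thus $[j]=[e]\circ x$ for some $x\in KK(SA,J)$. It follows that $SA$ is a retract of $J$. By Bott periodicity $A$ is a retract of $SJ$, which has the LLP.

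(3)$\Rightarrow$(5). Let $A$ be a retract of a separable algebra $J$ with the LLP. The algebra $B=SA\otimes\K$ is exact, and $SJ\otimes\K$ has the LLP. By \cite{HT} there are cpc asymptotic morphisms $B\to SJ\otimes\K\to B$ whose composition is homotopic to $\id_B$. Such a homotopy satisfies the hypothesis of Theorem~\ref{telescope}. Let $N$, $\alpha$ and $\beta$ be as in its conclusion. Suspending and stabilizing $\alpha$ and $\beta$, and using \cite{HT} again, we see that $B$ is a retract of $N$ in $KK$. Hence $A$ is a retract of the nuclear algebra $SN$.

Finally, consider the class of separable $C^*$-algebras that are $KK$-equivalent to separable nuclear ones, inside the triangulated category $KK$ of \cite{MN}. It is closed under suspensions and countable direct sums. It is also closed under cones, because an element of $KK_1(N_1,N_2)$ is represented by a semisplit extension of $N_1$ by $N_2\otimes\K$, whose middle term is nuclear when $N_1$ and $N_2$ are. A triangulated subcategory closed under countable direct sums is closed under retracts \cite[Proposition 1.6.8]{Ne}. So $A$ belongs to the class.
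\end{proof}

\begin{remark}\label{exactneeded}
Theorem~\ref{A} is false without exactness. Let $A=C_r^*(\Lambda)$, where $\Lambda$ is a cocompact lattice in $Sp(n,1)$ with $n\ge2$, and let $J$ be as in \eqref{free}. Since $SJ\otimes\K$ has the lifting property, every asymptotic morphism out of it is equivalent to a cpc one. So $J$ satisfies (1)--(3), by \cite{HT}.

Skandalis \cite{S1} showed that $A\omax A\to A\otimes A$ is not an isomorphism on $K$-theory. As $A$ is exact, \eqref{free} remains exact after taking either tensor product with $A$, and the middle term remains contractible. Hence $J\omax A\to J\otimes A$ is not an isomorphism on $K$-theory either. By \cite{S1}, $J$ is not $K$-nuclear.
\end{remark}

\section{Equivariant lifts and amenability}\label{sec:eq}

In this section $G$ is a countable group. Following Anantharaman-Delaroche \cite{AD}, an action of $G$ on an abelian von Neumann algebra $Z$ is \emph{amenable} if there is an equivariant conditional expectation $\ell^\infty(G,Z)\to Z$, where $G$ acts diagonally on $\ell^\infty(G,Z)$. An action on a $C^*$-algebra $A$ is amenable if the action on the center of $A^{**}$ is. In that case the diagonal action on $A\otimes D$ is amenable for every $G$-algebra $D$, and $A\rtimes G$ is nuclear if $A$ is \cite{AD}.

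\subsection{Stable lifts and crossed products}

Full crossed products are functorial for equivariant cpc maps; see \cite{BEW}. We write $u_g$ for the canonical unitaries.

\begin{lemma}\label{stable}
An equivariant cpc map $\varphi\colon A\to E/I$ is stably liftable if and only if $\varphi\rtimes G$ has a cpc lift $A\rtimes G\to E\rtimes G$.
\end{lemma}

\begin{proof}
There is a natural isomorphism $(E\otimes\K_G)\rtimes G\cong(E\rtimes G)\otimes\K_G$, because the action on $\K_G$ is inner. So a stable lift induces a cpc lift of $(\varphi\rtimes G)\otimes\id_{\K_G}$. Compressing to a rank one corner gives a lift of $\varphi\rtimes G$.

Conversely, let $\Phi$ be a cpc lift of $\varphi\rtimes G$, and let $\mathbb E\colon E\rtimes G\to E$ be the canonical expectation. Using the matrix units of $\K_G$, put
\[
\Psi(a\otimes e_{g,h})=\mathbb E\big(u_g\Phi(u_g^*au_h)u_h^*\big)\otimes e_{g,h}.
\]
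This map is composed of conjugations by diagonal unitaries and entrywise applications of $\Phi$ and $\mathbb E$, so it is cpc. The formula shows that it is equivariant and lifts $\varphi\otimes\id_{\K_G}$.
\end{proof}

\subsection{The test extension}

Let $W$ be the group generated by involutions $b_h$, for $h\in G$, subject to the requirement that the commutators $c_{g,h}=[b_g,b_h]$ are central. The commutator subgroup $Q$ is a vector space over $\Z/2$ with basis the $c_{g,h}$, indexed by the two-element subsets of $G$, and $W/Q=\bigoplus_G\Z/2$. To see that there are no further relations, order $G$ linearly and realize $W$ by the bilinear cocycle $(v,v')\mapsto\sum_{g>h}v_gv'_hc_{g,h}$.

The group $W$ is locally finite, and $G$ acts on it by $g\cdot b_h=b_{gh}$. The surjection in Theorem~\ref{B} is $C^*(W)\to C^*(W/Q)=C(X)$. Put $\Gamma=W\rtimes G$, so that $\Gamma/Q=(\Z/2)\wr G$.

For a symmetric subset $\Sigma\subseteq G$ containing $e$, let $Q_\Sigma$ be the span of the $c_{g,h}$ with $g^{-1}h\in\Sigma$. This is a normal subgroup of $\Gamma$. Let $\tau_\Sigma$ be the state on $C^*(Q)$ given by the indicator function of $Q_\Sigma$. As a probability measure on the characters $\chi$ of $Q$, it makes the signs $\chi(c_{g,h})$ with $g^{-1}h\notin\Sigma$ independent and uniformly distributed. Finally, put $p_h=(1+b_h)/2\in C^*(W)$.

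\begin{lemma}\label{product}
Let $h_0,\dots,h_k\in G$ and $Y=p_{h_0}\cdots p_{h_k}$. Suppose that $F=\{h_0,\dots,h_k\}$ contains $l$-element subsets $F_1$ and $F_2$ such that $g^{-1}h\notin\Sigma$ for all $g\in F_1$ and $h\in F_2$. Then there is $y\in C^*(Q)$ with $YY^*\le y$ and $\tau_\Sigma(y)\le2^{(1-l)/2}$.
\end{lemma}

\begin{proof}
Let $n=|F|$. Decompose the group algebra of the finite group $\langle b_h:h\in F\rangle$ according to the characters $\chi$ of its commutator subgroup, with central projections $e_\chi$. Each $\chi$ defines an alternating form on $(\Z/2)^F$, of rank $2m$ say, where $m=m(\chi)$. The corresponding summand is a twisted group algebra of $(\Z/2)^F$. It is a sum of $2^{n-2m}$ copies of $M_{2^m}$, and its canonical trace takes the value $2^{m-n}$ on minimal projections.

Expand $Ye_\chi$ as an average of $2^{k+1}$ monomials. Up to sign, each of the $2^n$ orthonormal ordered monomials in the $b_h$ occurs equally often. All coefficients therefore have modulus at most $2^{-n}$, and
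\[
\|Ye_\chi\|^2\le2^{n-m}\|Ye_\chi\|_2^2\le2^{-m}.
\]
So $y=\sum_\chi2^{-m(\chi)}e_\chi$ dominates $YY^*$.

The sets $F_1$ and $F_2$ are disjoint, since $e\in\Sigma$. Under $\tau_\Sigma$, the $F_1\times F_2$ block of the form is thus a uniformly random $l\times l$ matrix $\Xi$ over $\Z/2$, and $2m\ge\rank\Xi$. The mean of $2^{-\rank\Xi}$ is the probability that $\Xi$ annihilates an independent uniformly random vector, which is at most $2^{1-l}$. The Cauchy--Schwarz inequality gives $\tau_\Sigma(y)\le2^{(1-l)/2}$.
\end{proof}

\subsection{A uniform spectral gap}

Let $G$ act on a $\sigma$-finite abelian von Neumann algebra $Z$, and let $\kappa$ be the Koopman covariant representation on $L^2(Z)$. Let $\mathcal C$ be the cone of self-adjoint finite sums $f=\sum_gf_gu_g$ with $f_g\in Z_+$, and let $\|f\|_r$ be the norm in the reduced crossed product. The following is a form of Kesten's criterion; compare \cite{Ka}. We include the proof.

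\begin{lemma}\label{kesten}
If the action on $Z$ is not amenable, then $\|f\|_r<\|\kappa(f)\|$ for some $f\in\mathcal C$.
\end{lemma}

\begin{proof}
Suppose that there is no such $f$, and let $\eta\in L^2(Z)$ be a strictly positive unit vector. In the regular representation, each $f\in\mathcal C$ maps positive functions to positive functions, so $\|f\|_r$ is the maximum of its spectrum. The convex cone $\{f-\langle\kappa(f)\eta,\eta\rangle1:f\in\mathcal C\}$ therefore contains no strictly negative element of $Z\rtimes_rG$. By the Hahn--Banach theorem there is a state $\omega$ with
\[
\omega(f)\ge\langle\kappa(f)\eta,\eta\rangle\qquad(f\in\mathcal C).
\]
Extend $\omega$ to $\ell^\infty(G,Z)\rtimes_rG$, and let $(\pi,\zeta)$ be its GNS representation.

On $Z$, the inequality between the two states is an equality. So $V(a\eta)=\pi(a)\zeta$ defines a $Z$-linear isometry $V$ on $L^2(Z)$. As $Z$ is maximal abelian, $V^*\pi(u_g)V=d_g\kappa(u_g)$ for a contraction $d_g\in Z$. Testing with $f=au_g+(au_g)^*$, for $a\in Z_+$, gives $\re d_g\ge1$. Hence $d_g=1$, and $V$ intertwines $\kappa(u_g)$ with $\pi(u_g)$. Now $x\mapsto V^*\pi(x)V$ is an equivariant conditional expectation $\ell^\infty(G,Z)\to Z$, a contradiction.
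\end{proof}

If $\zeta$ is a vector in a normal representation of $Z$, let $|\zeta|\in L^2(Z)_+$ be the positive vector that induces the same functional on $Z$. In a direct integral decomposition, this is the fiberwise norm. Thus
\[
|\langle a\zeta_1,\zeta_2\rangle|\le\langle a|\zeta_1|,|\zeta_2|\rangle\quad\text{and}\quad|x\zeta|\le|\zeta|
\]
for $a\in Z_+$ and for contractions $x$ commuting with $Z$. We let $\Gamma$ act on $Z$ through $G$. The important feature of the next estimate is that $\theta$ does not depend on $\Sigma$.

\begin{prop}\label{gap}
Let $f=\sum_{s\in S}f_su_s\in\mathcal C$, with $S$ finite and symmetric and $e\in S$. Suppose that $\|\kappa(f)\|=1$ and $\rho=\|f\|_r<1$. Then there is $\theta<1$ with the following property. Suppose that we are given:
\begin{itemize}
\item a finite symmetric set $\Sigma\subseteq G$ containing $e$;
\item a normal unital representation of $Z$ and a unitary representation $\Pi$ of $\Gamma$ which form a covariant pair;
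\item contractions $x_s$, for $s\in S$, commuting with $Z$ and $\Pi(W)$;
\item a vector $\xi$, and a unit vector $\eta\in L^2(Z)_+$, such that
\begin{equation}\label{marginal}
\langle a\Pi(y)\xi,\xi\rangle\le\tau_\Sigma(y)\langle a\eta,\eta\rangle\qquad(a\in Z_+,\ y\in C^*(Q)_+).
\end{equation}
\end{itemize}
Then $T=\sum_{s\in S}f_sx_s\Pi(p_eu_sp_e)$ satisfies $\re\langle T\xi,\xi\rangle\le\theta$.
\end{prop}

\begin{proof}
The commutant of $Z\cup\Pi(W)$ is normalized by $\Pi(G)$, and $f$ is self-adjoint. So $\re T$ has the same form as $T$, with different contractions $x_s$, and we may assume that $T$ is self-adjoint.

Let $k=6j$. For a path $\mathbf s=(s_1,\dots,s_k)\in S^k$, put $h_0=e$, $h_i=s_1\cdots s_i$ and
\[
w_{\mathbf s}=\prod_{i=1}^kh_{i-1}\cdot f_{s_i}\in Z_+,\qquad Y_{\mathbf s}=p_{h_0}\cdots p_{h_k}.
\]
Then
\[
f^k=\sum_{\mathbf s}w_{\mathbf s}u_{h_k}\quad\text{and}\quad T^k=\sum_{\mathbf s}w_{\mathbf s}x_{\mathbf s}\Pi(Y_{\mathbf s})\Pi(h_k),
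\]
where the $x_{\mathbf s}$ are contractions commuting with $Z$ and $\Pi(W)$. Give $\mathbf s$ the weight $\nu(\mathbf s)=\langle w_{\mathbf s}\kappa(u_{h_k})\eta,\eta\rangle\ge0$. The total weight is $\langle\kappa(f)^k\eta,\eta\rangle\le1$.

The coefficients of $f^n$ have norm at most $\rho^n$. So for a finite set $F\subseteq G$, the part of $f^n$ supported in $F$ has norm at most $|F|\rho^n$ in the representation $\kappa$. Since $\|\kappa(f)\|=1$, it follows that
\begin{equation}\label{return}
\nu\{\mathbf s:h_i^{-1}h_{i'}\in F\}\le|F|\rho^{i'-i}\qquad(i<i').
\end{equation}
Fix $\delta>0$ with $|S|^\delta\rho\le1$, and put $l=\lfloor\delta j\rfloor$. Call $\mathbf s$ \emph{good} if neither $h_{2j}$ nor $h_{4j}^{-1}h_{6j}$ is a product of $l$ elements of $S$, and $h_i^{-1}h_{i'}\notin\Sigma$ whenever $i\le2j$ and $i'\ge4j$. By \eqref{return}, the paths that are not good have total weight at most
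\[
2\rho^j+(2j+1)^2|\Sigma|\rho^{2j}.
\]

By \eqref{marginal} we have $|\xi|\le\eta$, and hence $|\Pi(h_k)\xi|\le\kappa(u_{h_k})\eta$ and $|\Pi(Y_{\mathbf s})^*\xi|\le\eta$. So the term of $\langle T^k\xi,\xi\rangle$ indexed by $\mathbf s$ has modulus at most $\nu(\mathbf s)$. A good path visits at least $l$ points in its first third and at least $l$ points in its last third. For such a path, Lemma~\ref{product} and \eqref{marginal} give the better estimate $|\Pi(Y_{\mathbf s})^*\xi|\le2^{(1-l)/4}\eta$. Since $k$ is even and $\|\xi\|\le1$, we conclude that
\[
\langle T\xi,\xi\rangle^{6j}\le\langle T^{6j}\xi,\xi\rangle\le2^{(1-l)/4}+2\rho^j+(2j+1)^2|\Sigma|\rho^{2j}.
\]
Taking roots and letting $j\to\infty$ proves the assertion with $\theta=\max\{2^{-\delta/4},\rho\}^{1/6}$.
\end{proof}

\subsection{The characterization of amenable actions}

Let $\Gamma$ act on a $G$-algebra $A$ through $G$. Then
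\[
(A\otimes C^*(W))\rtimes G=A\rtimes\Gamma\quad\text{and}\quad(A\otimes C(X))\rtimes G=A\rtimes(\Gamma/Q).
\]

\begin{thm}\label{section}
Let $A$ be a $G$-algebra. If $A\rtimes\Gamma\to A\rtimes(\Gamma/Q)$ has a cpc section, then the action of $G$ on $A$ is amenable.
\end{thm}

\begin{proof}
Let $\varphi$ be such a section, and suppose that the action is not amenable. Since $G$ is countable, the center of $A^{**}$ is a product of invariant $\sigma$-finite summands. The action on one of them, say $Z$, is not amenable. Let $M$ be the summand of $A^{**}$ with center $Z$. Let it act in standard form on $H$, with canonical implementing unitaries $U_\gamma$ for $\gamma\in\Gamma$. These are trivial on $W$. Choose $f$ by Lemma~\ref{kesten}, normalized so that $\|\kappa(f)\|=1$, and let $S$ and $\theta$ be as in Proposition~\ref{gap}.

\emph{A test element.} Choose a unit vector $\eta\in L^2(Z)_+$ with $\langle\kappa(f)\eta,\eta\rangle>\theta$. A faithful normal state on $Z$ is a vector state on $H$, so there is a $Z$-linear isometry $V\colon L^2(Z)\to H$. Put $\xi_0=V\eta$. For $s\in S$, the vectors $U_s\xi_0$ and $V\kappa(u_s)\eta$ induce the same functional on $Z$. So a partial isometry in $Z'=(M\cup M')''$ takes the first to the second. By Kaplansky's theorem there are $\tilde x_s\in A\odot M'$, of norm at most one in $A\omax M'$, such that
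\begin{equation}\label{large}
\re\sum_{s\in S}\langle f_s\tilde x_sU_s\xi_0,\xi_0\rangle>\theta .
\end{equation}
Let $\mathcal D=M'\rtimes\Gamma$ be the full crossed product for the action $\operatorname{Ad}U$. Define $\Delta$ on the group algebra of $\Gamma$ by $\Delta(u_\gamma)=u_{\gamma Q}\otimes u_\gamma$, and put
\[
\mathbf T=\sum_{s\in S}(1\otimes f_s)\,\tilde x_s\,\Delta(p_eu_sp_e)\ \in\ \big(A\rtimes(\Gamma/Q)\big)\odot\mathcal D .
\]

\emph{A family of positive functionals.} For a symmetric set $\Sigma\ni e$, define commuting representations $L_\Sigma$ of $A\rtimes\Gamma$ and $R_\Sigma$ of $\mathcal D$ on $\ell^2(\Gamma/Q_\Sigma,H)$ by
\begin{align*}
(L_\Sigma(a)\zeta)(t)&=a\zeta(t),&(L_\Sigma(u_\gamma)\zeta)(t)&=U_\gamma\zeta(\gamma^{-1}t),\\
(R_\Sigma(a')\zeta)(t)&=U_ta'U_t^*\zeta(t),&(R_\Sigma(u_\gamma)\zeta)(t)&=\zeta(t\gamma),
\end{align*}
for $a\in A$ and $a'\in M'$. Let $\xi_\Sigma=\delta_e\otimes\xi_0$. Then
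\[
\omega_\Sigma(x\otimes y)=\langle L_\Sigma(\varphi(x))R_\Sigma(y)\xi_\Sigma,\xi_\Sigma\rangle
\]
defines a positive contractive functional on $(A\rtimes(\Gamma/Q))\omax\mathcal D$.

Suppose that $\Sigma$ is finite. Let $(\pi,\xi)$ be the GNS representation of $\omega_\Sigma$, extended to multipliers. The algebra $Z\subseteq\mathcal D$ acts normally in $\pi$, because it does in $R_\Sigma$. It forms a covariant pair with $\Pi=\pi\circ\Delta$, and the contractions $x_s=\pi(\tilde x_s)$ commute with $Z$ and $\Pi(W)$. Since $\varphi$ is cpc,
\[
\langle\pi(1\otimes y)\xi,\xi\rangle\le\langle R_\Sigma(y)\xi_\Sigma,\xi_\Sigma\rangle\qquad(y\in\mathcal D_+).
\]
For $c\in Q$ and $a\in Z$ we have $\Delta(u_c)=1\otimes u_c$ and $\langle R_\Sigma(au_c)\xi_\Sigma,\xi_\Sigma\rangle=\tau_\Sigma(c)\langle a\eta,\eta\rangle$. So \eqref{marginal} holds, and Proposition~\ref{gap} gives
\begin{equation}\label{small}
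\re\omega_\Sigma(\mathbf T)\le\theta .
\end{equation}

\emph{The limit.} Let $\Sigma$ increase through finite sets to $G$. The number
\[
\langle L_\Sigma(au_\gamma)R_\Sigma(a'u_{\gamma'})\xi_\Sigma,\xi_\Sigma\rangle
\]
is the indicator of the condition $\gamma\gamma'^{-1}\in Q_\Sigma$, multiplied by a quantity independent of $\Sigma$. As $Q_\Sigma$ increases to $Q_G=Q$, it follows by boundedness and density that $\omega_\Sigma(\mathbf T)\to\omega_G(\mathbf T)$.

The representation $L_G$ factors through $A\rtimes(\Gamma/Q)$, and $\varphi$ is a section. So $\omega_G$ is the vector functional of $\xi_G$ in the product of these two commuting representations. There $\Delta(u_\gamma)$ acts on $\delta_e\otimes H$ as $U_\gamma$. In particular, $\Delta(p_e)$ acts on this subspace as the identity. Hence
\[
\omega_G(\mathbf T)=\sum_{s\in S}\langle f_s\tilde x_sU_s\xi_0,\xi_0\rangle ,
\]
and \eqref{large} contradicts \eqref{small}.
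\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If (1) holds, then $(A\otimes D)\rtimes G$ is separable and nuclear for every separable nuclear $G$-algebra $D$. The Choi--Effros theorem gives (4), and together with Lemma~\ref{stable} it gives (2). Condition (3) is a special case of (2). Finally, each of (3) and (4) provides a cpc section of $A\rtimes\Gamma\to A\rtimes(\Gamma/Q)$, in the first case by Lemma~\ref{stable}. So each implies (1), by Theorem~\ref{section}.
\end{proof}

\end{document}
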